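\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\Thin}{\mathsf{T}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\id}{\mathrm{id}}

\title{Thin products of every order\\ and maximum-weight boxes in time $O(n^{d-\eps})$,\\
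with weighted hypercliques and progressions in sparse sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ weighted points in $\R^d$, the Maximum-Weight Box problem asks for an axis-parallel box whose points have the largest total weight. The best known running time is $O(n^d)$, and Barbay, Chan, Navarro and P\'erez-Lantero conjectured that this exponent is optimal. We show that it is not, for polynomially bounded integer weights. For every fixed $d\ge2$ we give a deterministic algorithm with running time $O(n^{d-\eps})$, where $\eps=\eps(d)>0$. In particular, a maximum-weight rectangle in the plane can be found in truly subquadratic time.

The main tool extends the thin matrix theorem of Alman and Vassilevska Williams, and of Majdoddin, from matrices to products of any constant number of arrays. Let $F(x)=\sum_{y\le D}\prod_{j\le k}X_j(x_{-j},y)$ for $x\in[N]^k$. For all $q,\gamma>0$, if $D$ is at most a small enough power of $N$, then preprocessing in time $\Ot(N^k/D^\gamma)$ allows any entry of $F$ to be computed in time $\Ot(D^q)$. The proof prunes the expansion of an exchange identity taken from the recent hyperclique algorithms.

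The same tool solves Exact-Weight and Minimum-Weight $k$-Clique in $h$-uniform hypergraphs polynomially faster than exhaustive search for all $k>h$; for $h\ge3$ this was known only when $k>2h$. It also finds a $k$-term arithmetic progression among $n$ integers of polynomial size, or a square among $n$ lattice points, in randomized truly subquadratic time.
\end{abstract}

\section{Introduction}\label{sec:intro}

Alman and Vassilevska Williams~\cite{AV26} showed that a sparse set of entries of a thin matrix product can be computed in less time than it takes to write the product down. They deduced truly subquadratic 3SUM and truly subcubic APSP. Majdoddin~\cite{Maj26} widened the range of this matrix theorem. He also gave reductions to it that build a hash modulus prime by prime, from counts that the theorem itself supplies. Both papers concern products of two matrices. We carry the method over to products of $k$ arrays and apply it to a geometric problem that neither paper considers.

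\emph{Maximum-Weight Box} takes $n$ points of $\R^d$ with positive or negative weights and asks for an axis-parallel box of the largest total weight. With weights $\pm1$ it is the problem of maximum bichromatic discrepancy, which Dobkin, Gunopulos and Maass~\cite{DGM96} solved in the plane in $O(n^2\log n)$ time; see also~\cite{CDP09}. Barbay, Chan, Navarro and P\'erez-Lantero~\cite{BCNP14} obtained $O(n^d)$ for every fixed $d\ge2$, using Chan's algorithm for weighted depth~\cite{Cha13}, and conjectured that this is optimal up to subpolynomial factors. Backurs, Dikkala and Tzamos~\cite{BDT16} proved the conjecture under the hypothesis that Max-Weight $k$-Clique needs $n^{k-o(1)}$ time.

That hypothesis was refuted in~\cite{AV26}. The reduction of~\cite{BDT16} goes from cliques to boxes, however, so the refutation gives no algorithm for boxes. To our knowledge no polynomial improvement over $n^d$ was known in any dimension $d\ge2$, even for weights $\pm1$. We give one in every dimension (Theorem~C).

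Table~\ref{tab:summary} lists the results. Throughout, weights are integers of polynomial size, and the savings do not depend on the degree of that polynomial.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}llll@{}}
problem & before & here & proof\\\hline
Maximum-Weight Box, $d\ge2$ & $n^d$ \cite{BCNP14} & $n^{d-\eps}$ & \S\ref{sec:box}\\
Weighted $k$-Clique, $h$-uniform, $3\le h<k\le2h$ & $N^k$ & $N^{k-\eps}$ & \S\ref{sec:exact}\\
Weighted constraints, treewidth $w\ge3$, domain $[N]$ & $N^{w+1}$ \cite{Dec99} & $N^{w+1-\eps}$ & \S\ref{sec:exact}\\
$k$-term progression among $n$ integers, $k\ge4$ & $n^2$ \cite{Eri99} & $n^{2-\eps}$ & \S\ref{sec:ap}
\end{tabular}
\caption{Running times up to subpolynomial factors (per constraint in the third row). Each $\eps$ is a positive constant depending on $d$, $h$, $w$ or $k$. The last algorithm is randomized and the others are deterministic.}
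\label{tab:summary}
\end{table}

\subsection{Thin products of every order}

For $x\in[N]^k$, let $x_{-j}$ be $x$ with its $j$-th coordinate deleted.

\begin{theoremA}[Theorem~\ref{thm:thin}]
For every $k\ge2$ and all $q,\gamma>0$ there is a $C$ such that the following holds whenever $D\ge2$ and $N\ge D^C$. Arrays $X_1,\dots,X_k\colon[N]^{k-1}\times[D]\to\Z$ with entries of absolute value $D^{O(1)}$ can be preprocessed deterministically in time $\Ot(N^k/D^\gamma)$, after which
\[
F(x)=\sum_{y\in[D]}\ \prod_{j=1}^kX_j(x_{-j},y)
\]
can be computed for any given $x\in[N]^k$ in time $\Ot(D^q)$.
\end{theoremA}

The case $k=2$ is contained in~\cite{AV26,Maj26}. For $k\ge3$, the hyperclique algorithms of Alman, Li, Pant, Pratt and Williams~\cite{ALP26} and of Fischer~\cite{Fis26} compute all the entries of such products together, with a small polynomial saving over the naive cost. Theorem~A differs in two respects. It answers single entries without ever forming the $N^k$ outputs. It also allows $\gamma$ to be large and $q$ to be small at the same time. The second property absorbs any overhead that is polynomial in $D$, and this is how we pay for the weights.

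\subsection{Weighted hypercliques}

The algorithms of~\cite{ALP26,Fis26}, and of~\cite{CIMY26} for $h=3$, refute the Hyperclique Hypothesis~\cite{LVW18} for unweighted hypergraphs. Encoding weights as exponents of a formal variable multiplies their running time by the range of the weights, which cancels the saving. As Fischer notes, a reduction of Abboud, Bringmann, Dell and Nederlof~\cite{ABDN18} removes the weights when $k>2h$. Our applications need the other extreme, $k=h+1$.

\begin{theoremB}[Corollary~\ref{cor:clique}]
For every $h\ge2$ there is an $\eps>0$ such that, for every fixed $k>h$, Exact-Weight, Minimum-Weight and Maximum-Weight $k$-Clique in $h$-uniform hypergraphs on $N$ vertices, with integer weights of absolute value $N^{O(1)}$, can be solved deterministically in time $O(N^{k-\eps})$.
\end{theoremB}

We prove the all-entries version, a $(\max,+)$-product of order $h$. It also speeds up variable elimination on tree decompositions (Corollary~\ref{cor:tw}).

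\subsection{Maximum-weight boxes}

\begin{theoremC}[Section~\ref{sec:box}]
For every $d\ge2$ there is an $\eps>0$ such that Maximum-Weight Box on $n$ points of $\R^d$, with integer weights of absolute value $n^{O(1)}$, can be solved deterministically in time $O(n^{d-\eps})$.
\end{theoremC}

No general position is assumed, and coordinates are only compared. The geometric fact behind the theorem is that the effect of moving a face of a box does not depend on where the opposite face is. Cut every axis into about $\sqrt n$ strips and choose a strip for each of the $2d$ faces. The best box for this choice is then a sum of terms, each of which ignores one of the $2d$ choices. This is a weighted clique problem with $k=2d$ and $h=2d-1$. The argument becomes too expensive when two strips share many points, and in that case a different decomposition leads to an ordinary $(\max,+)$-product.

\subsection{Progressions and similar copies}

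For subsets of $\{0,\dots,U\}$, a reduction of Dudek et al.~\cite{DFG26} and the hyperclique algorithms detect a $k$-term progression in time $O(U^{2-\eps})$~\cite{ALP26,Fis26}. For $n$ integers from a much larger range this does not improve on quadratic time in $n$. Only the case $k=3$ follows from 3SUM.

Fix distinct Gaussian integers $\lambda_1,\dots,\lambda_k$, where $k\ge3$. A \emph{copy} of this pattern is a tuple $(a+\lambda_j\delta)_{j\le k}$ with $a,\delta\in\C$ and $\delta\ne0$. The pattern $0,1,\dots,k-1$ gives arithmetic progressions, and $0,1,1+i,i$ gives squares of any size and orientation.

\begin{theoremD}[Section~\ref{sec:ap}]
For every fixed pattern there are an $\eps>0$ and a randomized $O(n^{2-\eps})$-time algorithm with the following property. Given $n$ Gaussian integers of absolute value $n^{O(1)}$, it finds a copy of the pattern among them with high probability if one exists, and it never reports a false copy.
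\end{theoremD}

\subsection{How to read the paper}

Part~I proves Theorem~A from the matrix theorem quoted in Section~\ref{sec:prelim}. Part~II uses nothing from Part~I except the statement of Theorem~A. Sections~\ref{sec:box} and~\ref{sec:ap} both build on Section~\ref{sec:exact} and are independent of each other.

\paragraph{Status.} Besides textbook facts, the proofs use Theorem~\ref{thm:matrix} below, Strassen's algorithm~\cite{Str69}, and, on small subproblems, the $O(n^d)$ algorithm of~\cite{BCNP14}. Every $\eps$ is effective but extremely small, and we do not compute it. Real weights are not covered.

\paragraph{Organisation and notation.} Section~\ref{sec:prune} prunes the exchange identity, and Section~\ref{sec:ds} builds the data structure. Section~\ref{sec:exact} treats weights, Section~\ref{sec:box} boxes and Section~\ref{sec:ap} patterns. Section~\ref{sec:novelty} assigns credit and lists open problems. The model is the word RAM with words of logarithmic length. The notation $\Ot$ hides polylogarithmic factors, $\log$ is to base $2$, and $[\,\cdot\,]$ around a condition is its indicator. Letters are reused between the two parts.

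\section{The matrix theorem and the statement $\Thin(k)$}\label{sec:prelim}

Let $\mathrm H(\theta)=-\theta\ln\theta-(1-\theta)\ln(1-\theta)$. We use the following form of the matrix theorem. The same statement with other constants is~\cite[Corollary~31]{AV26}.

\begin{theorem}[{\cite[Corollary~7.3]{Maj26}}]\label{thm:matrix}
Let $c>5$ and $0<\theta<0.8$, and put
\[
\gamma_0=\theta\log\frac{c-1}4,\qquad q_0=\frac{\mathrm H(\theta)+\theta\ln4}{\ln2}.
\]
There is an explicit $R=R(c,\theta)>0$ such that the following holds for every $\eps<R$. Matrices $X\in\Z^{N\times D}$ and $Y\in\Z^{D\times N}$ with $2\le D\le N^\eps$ and entries of absolute value $N^{O(1)}$ can be preprocessed deterministically in time $O(N^2\log^3\!D/D^{\gamma_0})$. Afterwards any entry of $XY$ can be computed in time $O(D^{q_0}\log D)$.
\end{theorem}

The exponent $q_0$ depends only on $\theta$ and tends to $0$ with $\theta$. For fixed $\theta$, the exponent $\gamma_0$ tends to infinity with $c$. So both can be prescribed at once, provided the product is thin enough.

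Our induction rearranges the bits of the index $x$, so we describe arrays by the bits they ignore.

\begin{definition}[tables and thin products]
Let $V$ be a finite set of bit positions. A \emph{table with room $R\subseteq V$} is a function $X\colon\{0,1\}^V\to\Z$ that does not depend on the bits in $R$. It is stored as an array of $2^{|V|-|R|}$ numbers. A \emph{thin product of order $k$} and \emph{inner dimension} $D$ is a function
\[
F(x)=\sum_{y\in[D]}\ \prod_{j=1}^kX_{j,y}(x),
\]
where each $X_{j,y}$ is a table with a room $R_j$ that does not depend on $y$. The rooms may overlap.
\end{definition}

In this section and in Part~I, words have $\Theta(|V|)$ bits and $\Ot$ hides powers of $|V|$.

\begin{definition}[$\Thin(k)$]\label{def:T}
$\Thin(k)$ is the statement that for all $q,\gamma>0$ there is an integer $C=C(k,q,\gamma)$ with the following property. For every $\ell\ge1$, every thin product of order $k$ with inner dimension at most $2^\ell$, rooms of at least $C\ell$ bits and entries of absolute value $2^{O(\ell)}$ can be preprocessed deterministically in time $\Ot(2^{|V|-\gamma\ell})$. Afterwards any value $F(x)$ can be computed in time $\Ot(2^{q\ell})$.
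\end{definition}

The constant in the bound $2^{O(\ell)}$ may affect the constant factors in the running times, but not $C$. If $C$ works, then so does every larger integer. For $\ell$ below any fixed threshold the statement is trivial, since a query can evaluate the sum directly.

$\Thin(k)$ implies Theorem~A for that $k$. To see this, pad $N$ to a power of two, let $R_j$ consist of the bits of the coordinate $x_j$, and take $\ell=\lceil\log D\rceil$.

\begin{lemma}\label{lem:base}
$\Thin(2)$ holds.
\end{lemma}

\begin{proof}
In Theorem~\ref{thm:matrix} choose $\theta$ with $q_0<q$, then $c$ with $\gamma_0>\gamma$, and then an integer $C_0>\max(1,1/R)$. Put $C=2C_0$. Choose disjoint sets $R_1'\subseteq R_1$ and $R_2'\subseteq R_2$ of $C_0\ell$ bits each, and fix all bits outside them. What remains of $F$ is a matrix product whose rows are indexed by the bits in $R_2'$ and whose columns are indexed by the bits in $R_1'$. After padding it has $D=2^\ell$ and $N=D^{C_0}$. There are $2^{|V|}/N^2$ such products, and we preprocess each in time $\Ot(N^2/D^\gamma)$. A query to $F$ is a query to one of them.
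\end{proof}

\part{Thin products of every order}

\paragraph{The idea.} We lower the order by merging two of the first three factors. If two factors had a large common room, their product would already be a table. We create a common room by exchanging bits of the second room with bits of the third, and we correct the error with a sum over both outcomes of the exchange. Once there are many corrections, the corrected product of the first two factors is invariant under a large group, so it is itself a table. This alternative comes from~\cite{ALP26,Fis26}.

For a data structure the number of resulting terms must be tiny, because every query visits all of them. We therefore prune the expansion after very few exchanges, much as the matrix theorem separates the leaves of its recursion at a low switching order. The corrections that such a term has collected are far too many to expand at query time. We move them into the inner dimension, where the induction hypothesis makes them almost free.

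\section{The pruned expansion}\label{sec:prune}

Let $F$ be a thin product of order $k\ge3$ and inner dimension at most $2^\ell$. Let $u,t,w,\rho$ be positive integers with $\rho\ge u$, and put $L=u+t-1$. Assume that
\begin{equation}\label{eq:room}
|R_j|\ge k\rho+(2w+1)L\qquad\text{for every }j.
\end{equation}
We can then choose the following pairwise disjoint subsets of $V$, one after another:
\begin{itemize}[nosep]
\item for each $j\le k$, a \emph{reserve} $R_j'\subseteq R_j$ of $\rho$ bits;
\item for each \emph{level} $i\le L$, blocks $Y_i\subseteq R_2$ and $Z_i\subseteq R_3$ of $w$ bits each, and a single \emph{control bit} $e_i\in R_1$.
\end{itemize}

Let $s_i\colon\{0,1\}^V\to\{0,1\}^V$ exchange the contents of $Y_i$ and $Z_i$ and flip $e_i$. These maps are commuting involutions, and they neither read nor change the reserves. For $A\subseteq[L]$ let $s_A$ be the composition of the $s_i$ with $i\in A$. Let $S_i$ be the linear operator $(S_iU)(x)=U(s_ix)$ on functions $U\colon\{0,1\}^V\to\Z$. The \emph{exchange identity} is
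\begin{equation}\label{eq:exchange}
\id=(\id+S_i)-S_i .
\end{equation}

\begin{lemma}[pruning]\label{lem:prune}
There is a family $\mathcal L$ of at most $\binom{u+t}t$ pairs $(A,B)$ of disjoint subsets of $[L]$ such that
\[
\id=\sum_{(A,B)\in\mathcal L}(-1)^{|A|}\prod_{i\in A}S_i\prod_{i\in B}(\id+S_i).
\]
Each pair is either an \emph{exchange leaf}, with $|A|=t$ and $|B|<u$, or a \emph{sum leaf}, with $|B|=u$ and $|A|<t$.
\end{lemma}

\begin{proof}
Expand the identity by~\eqref{eq:exchange} at the levels $1,2,\dots$ in turn. This gives a binary tree, in which a branch puts level $i$ into $A$ if it takes $-S_i$ and into $B$ otherwise. Stop a branch as soon as $|A|=t$ or $|B|=u$, which happens by level $L$. The operator at an inner node is the sum of the operators at its two children, so the leaves sum to $\id$.

The leaves form a prefix-free set of words in the two choices. Each can be padded to a word with exactly $t$ choices of the first kind and $u$ of the second. Distinct leaves give distinct padded words, so there are at most $\binom{u+t}t$ leaves.
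\end{proof}

Apply the lemma to $U_y:=X_{1,y}X_{2,y}$ for every $y$. This gives
\begin{equation}\label{eq:split}
F=\sum_{(A,B)\in\mathcal L}(-1)^{|A|}F_{A,B},\qquad
F_{A,B}(x):=\sum_{y}\sum_{B'\subseteq B}U_y(s_{A\cup B'}x)\prod_{j=3}^kX_{j,y}(x).
\end{equation}
The next two lemmas show that every $F_{A,B}$ has order $k-1$, possibly after a change of variable. In both lemmas the new entries are sums of at most $2^u$ products of at most two old entries.

\begin{lemma}[exchange leaves]\label{lem:exleaf}
Let $(A,B)$ be an exchange leaf, and assume $tw\ge\rho$. Then $F_{A,B}$ is a thin product of order $k-1$ with inner dimension at most $2^{\ell+u}$ and rooms of at least $\rho$ bits. Its tables can be written down in time $\Ot(2^{|V|+\ell+u-\rho})$.
\end{lemma}

\begin{proof}
Take the pair $(y,B')$ as the inner index, and write $s=s_{A\cup B'}$. The factors are
\[
X_{1,y}\circ s,\qquad (X_{2,y}\circ s)\cdot X_{3,y},\qquad X_{4,y},\ \dots,\ X_{k,y}.
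\]
The first has room $R_1'$, and $X_{j,y}$ has room $R_j'$ for $j\ge4$.

Consider the second factor and a level $i\in A$. The map $s$ moves the content of $Z_i$ to $Y_i\subseteq R_2$, where $X_{2,y}$ ignores it. The table $X_{3,y}$ ignores $Z_i\subseteq R_3$ as well. So the second factor has the room $\bigcup_{i\in A}Z_i$, which has $tw\ge\rho$ bits and does not depend on $(y,B')$. There are $O(2^{\ell+u})$ tables, each with at most $2^{|V|-\rho}$ entries, and each entry takes time $\Ot(1)$.
\end{proof}

\begin{lemma}[sum leaves]\label{lem:sumleaf}
Let $(A,B)$ be a sum leaf. There is an involution $\pi$ of $\{0,1\}^V$, computable in time $\Ot(1)$, such that $F_{A,B}\circ\pi$ is a thin product of order $k-1$ with inner dimension at most $2^\ell$ and rooms of at least $u$ bits. Its tables can be computed in time $\Ot(2^{|V|+\ell-u/6})$.
\end{lemma}

\begin{proof}
Put $T_y(x):=\sum_{B'\subseteq B}U_y(s_{A\cup B'}x)$, so that $F_{A,B}=\sum_yT_y\prod_{j\ge3}X_{j,y}$. For $i\in B$, replacing $x$ by $s_ix$ only permutes the summands of $T_y$. Hence $T_y\circ s_i=T_y$.

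Let $E=\{e_i:i\in B\}$. Define $\pi(x)$ by exchanging the contents of $Y_i$ and $Z_i$ for each $i\in B$ whose control bit is $1$ in $x$, without flipping any bit. Let $x^0$ be $x$ with the bits in $E$ set to $0$. Then $\pi(x)=s_{B''}x^0$, where $B''$ is the set of those levels. Therefore
\[
T_y(\pi(x))=T_y(x^0),
\]
and $T_y\circ\pi$ is a table with room $E$, which has $u$ bits. For $j\ge3$ the function $X_{j,y}\circ\pi$ has room $R_j'$, because $\pi$ neither reads nor changes the reserves. These are the $k-1$ factors. The last $k-2$ of them are written down in time $\Ot(2^{|V|+\ell-\rho})$, and $\rho\ge u$.

It remains to compute $T_y(x^0)$ for all $y$ and $x^0$. Fix $y$ and the bits outside $E\cup R_1'\cup R_2'$. The number $X_{1,y}(s_{A\cup B'}x^0)$ now depends only on $B'$ and the bits in $R_2'$. The number $X_{2,y}(s_{A\cup B'}x^0)$ depends only on $B'$ and the bits in $R_1'$. So the wanted values are the entries of the product of a $2^\rho\times2^u$ matrix and a $2^u\times2^\rho$ matrix. Strassen's algorithm, applied to square blocks of side $2^u$, computes this product in $O(2^{2\rho+0.81u})$ operations. There are at most $2^{\ell+|V|-u-2\rho}$ such products, so the total time is $\Ot(2^{|V|+\ell-0.19u})$.
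\end{proof}

\section{The data structure}\label{sec:ds}

\begin{theorem}\label{thm:thin}
$\Thin(k)$ holds for every $k\ge2$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:base} is the case $k=2$. Let $k\ge3$, assume $\Thin(k-1)$, and let $0<q\le1$ and $\gamma>0$.

\emph{Parameters.} Choose the following constants, in this order.
\begin{enumerate}[label=(\arabic*),nosep]
\item An integer $a\ge\max\{C(k-1,q/2,\gamma+1),\ 6(\gamma+2)\}$.
\item A number $\theta\in(0,1]$ with $2\theta\log\bigl(e(a/\theta+1)\bigr)\le q/2$. It exists because the left side tends to $0$ with $\theta$.
\item An integer $b\ge\max\{C(k-1,\,q/(2a+2),\,\gamma+1),\ \gamma+2\}$.
\item The integers $w=\lceil b(a+1)/\theta\rceil$ and $C=(a+1)(kb+2w+1)$.
\end{enumerate}
We may assume $\ell\ge1/\theta$. Put
\[
u=a\ell,\qquad t=\lceil\theta\ell\rceil,\qquad \ell'=\ell+u=(a+1)\ell,\qquad \rho=b\ell'.
\]
Then $\rho\ge u$, $tw\ge\rho$ and $L\le\ell'$. So rooms of $C\ell$ bits satisfy~\eqref{eq:room}. Since $\theta\ell\le t\le2\theta\ell$, choice (2) gives
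\begin{equation}\label{eq:few}
|\mathcal L|\le\Bigl(\frac{e(u+t)}t\Bigr)^t\le\bigl(e(a/\theta+1)\bigr)^{2\theta\ell}\le2^{q\ell/2}.
\end{equation}

\emph{An exchange leaf.} By Lemma~\ref{lem:exleaf} we obtain a product of order $k-1$ with inner dimension at most $2^{\ell'}$ and rooms of at least $b\ell'$ bits. Writing its tables takes time $\Ot(2^{|V|-(b-1)\ell'})$. By choice (3), $\Thin(k-1)$ applies with $\ell'$ in place of $\ell$. Writing and preprocessing together take time $\Ot(2^{|V|-(\gamma+1)\ell})$. A query takes time $\Ot(2^{q\ell'/(2a+2)})=\Ot(2^{q\ell/2})$.

\emph{A sum leaf.} By Lemma~\ref{lem:sumleaf} we obtain a product of order $k-1$ with inner dimension at most $2^\ell$ and rooms of at least $a\ell$ bits. Computing its tables takes time $\Ot(2^{|V|+\ell-a\ell/6})$. By choice (1), $\Thin(k-1)$ applies, and again the tables and the preprocessing take time $\Ot(2^{|V|-(\gamma+1)\ell})$. We obtain $F_{A,B}(x)$ from a query at $\pi(x)$, in time $\Ot(2^{q\ell/2})$.

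In both cases the entries have absolute value $2^{O(\ell)}$, as $\Thin(k-1)$ requires.

\emph{Total.} We preprocess every leaf. By~\eqref{eq:few} this takes time $\Ot(2^{|V|-\gamma\ell})$. A query to $F$ asks every leaf once and adds the answers with the signs of~\eqref{eq:split}. It takes time $\Ot(2^{q\ell/2}\cdot2^{q\ell/2})$.
\end{proof}

\part{Reductions}

\section{Exact and $(\max,+)$-products of order $k$}\label{sec:exact}

Let $w_1,\dots,w_k\colon[N]^{k-1}\times[N]\to\Z$ be arrays, and put
\[
\sigma(x,y):=\sum_{j=1}^kw_j(x_{-j},y)\qquad(x\in[N]^k,\ y\in[N]).
\]
All input numbers in this section have absolute value at most $U=N^{O(1)}$, and $N$ is assumed to be large.

\begin{theorem}[exact products]\label{thm:exact}
For every $k\ge2$ there is an $\eps_k\in(0,\frac12]$ such that the following can be done deterministically in time $O(N^{k+1-\eps_k})$. Given the arrays $w_j$ and targets $\tau\colon[N]^k\to\Z$, find for every $x\in[N]^k$ a $y$ with $\sigma(x,y)=\tau(x)$, or report that there is none.
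\end{theorem}

\begin{proof}
Let $C\ge2$ be the constant of Theorem~A for $q=1/(12k)$ and $\gamma=1$. Put $\eta=1/(3kC)$, $D=\lfloor N^\eta\rfloor$ and $P=\lceil D^{1/4}\rceil$. Cut the range of $y$ into $\lceil N/D\rceil$ pieces of at most $D$ values, and process the pieces one at a time. For the current piece $\Delta$ and a modulus $m$, let
\[
\cnt_m(x):=\#\{y\in\Delta:\ \sigma(x,y)\equiv\tau(x)\pmod m\}.
\]

\emph{One evaluation.} Let $m\le D^3$. For a residue $r$ modulo $m$ consider
\[
F_r(x):=\sum_{y\in\Delta}\ \sum_{r_1+\dots+r_k\equiv r}\ \prod_{j=1}^k\bigl[w_j(x_{-j},y)\equiv r_j\bigr],
\]
where the $r_j$ range over the residues modulo $m$. Then $\cnt_m(x)=F_r(x)$ for $r\equiv\tau(x)$. Each $F_r$ is a product of $0/1$ arrays with inner dimension at most $Dm^{k-1}\le D^{3k}$. Since $N\ge(D^{3k})^C$, Theorem~A applies with $D^{3k}$ in place of $D$.

Writing the arrays for all $m$ residues takes time $\Ot(D^{3k+3}N^{k-1})\le\Ot(N^k)$. Preprocessing them takes time $\Ot(mN^k/D^{3k})\le\Ot(N^k)$. Each $x$ then needs one query, of cost $\Ot(D^{1/4})$. So all the counts $\cnt_m(x)$ are computed in time $\Ot(N^kD^{1/4})$.

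\emph{Choosing the modulus.} A \emph{false positive} modulo $m$ is a pair $(x,y)$ with $y\in\Delta$ for which $\sigma(x,y)-\tau(x)$ is a nonzero multiple of $m$. Let $f(m)$ be their number, so that $f(1)\le N^kD$. The difference $\sum_x\cnt_m(x)-f(m)$ is the number of true solutions, and it does not depend on $m$.

Start with $m=1$ and repeat the following nine times. Evaluate $\sum_x\cnt_{mp}(x)$ for every prime $p\in[P,2P)$ that does not divide $m$. Then multiply $m$ by a prime that minimises this sum. That prime also minimises $f(mp)$. All the moduli that occur are below $(2P)^9\le D^3$.

By the prime number theorem there are at least $P/(4\ln P)$ candidates in each step. A nonzero integer of absolute value at most $(k+1)U$ is divisible by at most $\ln((k+1)U)/\ln P$ of them. Averaging over the candidates shows that each step multiplies $f$ by at most $4\ln((k+1)U)/P$. So the final modulus has
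\[
f(m)\le N^kD\cdot\Ot(D^{-9/4})\le N^k/D.
\]

\emph{Scans.} For each $x$ that has no answer yet and has $\cnt_m(x)>0$, scan $\Delta$ for a solution. No solution is missed, since a solution is counted modulo every $m$. An unsuccessful scan contains a false positive, so the unsuccessful scans cost $O(N^k)$ per piece. Each $x$ has at most one successful scan in the whole algorithm, so the successful scans cost $O(N^kD)$ in total.

\emph{Total.} A piece needs at most $9P$ evaluations and thus time $\Ot(N^kD^{1/2})$. All pieces together take time $\Ot(N^{k+1}/D^{1/2})$. We may take $\eps_k=\eta/3$.
\end{proof}

\begin{corollary}[$(\max,+)$-products]\label{cor:maxplus}
The values $\max_y\sigma(x,y)$ for all $x\in[N]^k$, together with maximising indices, can be computed deterministically in time $\Ot(N^{k+1-\eps_k})$.
\end{corollary}

\begin{proof}
Add a constant to all weights to make them nonnegative. Let $M_i(x)$ be the maximum for the weights $\lfloor w_j/2^i\rfloor$. It is $0$ for some $i=O(\log U)$, and
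\[
2M_{i+1}(x)\le M_i(x)\le2M_{i+1}(x)+k.
\]
So $k+1$ applications of Theorem~\ref{thm:exact}, with the targets $2M_{i+1}(x)+r$ for $r=0,\dots,k$, determine $M_i$ from $M_{i+1}$. The last round also supplies the indices.
\end{proof}

Entries $-\infty$ are allowed here, since they can be replaced by a sufficiently negative integer of polynomial size.

\begin{corollary}[weighted cliques]\label{cor:clique}
Let $G\colon[N]^{k+1}\to\Z$ be a sum of a constant number of given arrays, each of which omits at least one of the $k+1$ variables. In time $\Ot(N^{k+1-\eps_k})$ one can find a maximum or a minimum of $G$, or a point at which $G$ takes a given value. Theorem~B follows.
\end{corollary}

\begin{proof}
Call the variables $x_1,\dots,x_k,y$. Group the arrays by an omitted variable, so that $G=w_0(x)+\sigma(x,y)$. Now apply Corollary~\ref{cor:maxplus} or Theorem~\ref{thm:exact}.

For Theorem~B, enumerate all but $h+1$ vertices of the clique. Every hyperedge omits one of the remaining $h+1$ vertices, so the first claim applies with $h$ in place of $k$. An $h$-tuple that is not a hyperedge, for example one with a repeated vertex, receives a prohibitive weight of polynomial size.
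\end{proof}

\begin{corollary}[bounded treewidth]\label{cor:tw}
Fix $w\ge2$. Consider a sum of $m\le N^{O(1)}$ integer tables, each depending on at most $w$ variables with domain $[N]$. Suppose a tree decomposition of width $w$ is given for the graph that joins two variables when they share a table. Then the sum can be maximised in time $\Ot(mN^{w+1-\eps_w})$.
\end{corollary}

\begin{proof}
Eliminate the variables in an order in which each has at most $w$ neighbours at the time of its elimination. Eliminating $y$ replaces the tables that contain $y$ by the maximum of their sum over $y$. This is a table on at most $w$ variables. With fewer than $w$ neighbours, direct evaluation costs $O(N^w)$ per table. With exactly $w$ neighbours, each table that contains $y$ omits one of them, and Corollary~\ref{cor:maxplus} applies. There are $O(m)$ eliminations and $O(m)$ tables in all.
\end{proof}

\section{Maximum-weight boxes}\label{sec:box}

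This section proves Theorem~C. The dimension $d\ge2$ is fixed, and $w(p)$ is the weight of the point $p$. A box containing no point has weight $0$.

\subsection{Cuts, strips and gains}

On each axis $u\in[d]$, number the points from $1$ to $n$ in the order of their coordinates, breaking ties arbitrarily. Let $\xi_u(p)$ be the number of $p$. A \emph{cut} on this axis is an element of $\{0,\dots,n\}$. A cut $c$ is \emph{admissible} if $c\in\{0,n\}$, or if the points numbered $c$ and $c+1$ have different coordinates.

A \emph{face} is a pair $v=(u,\pm)$. Its sign is $\sgn(v)=\pm1$, and $\bar v$ is the opposite face on the same axis. For a vector $c=(c_v)$ with one cut for each of the $2d$ faces, put
\[
\chi_u(p,c):=[\xi_u(p)\le c_{(u,+)}]-[\xi_u(p)\le c_{(u,-)}],\qquad
W(c):=\sum_pw(p)\prod_{u=1}^d\chi_u(p,c).
\]
Call $c$ \emph{proper} if all its cuts are admissible and $c_{(u,-)}\le c_{(u,+)}$ for all $u$. Proper vectors describe exactly the sets of points that a box can contain. So the task is to maximise $W$ over the proper vectors.

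A point $p$ is \emph{inside} an interval of cuts $[z,z']$ on axis $u$ if $z<\xi_u(p)\le z'$. If $p$ is not inside, then it lies on the same side of all the cuts in the interval. To \emph{split} an interval at $p$ is to divide it between the cuts $\xi_u(p)-1$ and $\xi_u(p)$. The point $p$ is inside neither of the two parts.

Let $s=\lceil\sqrt{n+1}\,\rceil$. On every axis, divide the cuts into at most $s$ intervals of at most $s$ cuts each, the \emph{strips}. Fewer than $s$ points are inside a strip, and a point is inside at most one strip per axis.

Write $c[v\leftarrow y]$ for $c$ with $c_v$ replaced by $y$. For a face $v$ on axis $u$ and a cut $y\ge c_v$,
\begin{equation}\label{eq:move}
W(c[v\leftarrow y])-W(c)=\sgn(v)\sum_{p:\ c_v<\xi_u(p)\le y}w(p)\prod_{u'\ne u}\chi_{u'}(p,c).
\end{equation}
The right side involves only points inside $[c_v,y]$, and \emph{it does not depend on $c_{\bar v}$}. For an interval $Z$ contained in the strip of $c_v$, with $\min Z\ge c_v$, define
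\[
\gain_v(Z,c):=\max_{y\in Z\text{ admissible}}W(c[v\leftarrow y])-W(c).
\]
This is $-\infty$ if $Z$ contains no admissible cut.

\begin{lemma}[evaluation]\label{lem:oracle}
After preprocessing in time $\Ot(s^{2d-1})$, any value $W(c)$ and any value $\gain_v(Z,c)$, with a maximising cut, can be computed in time $\Ot(1)$.
\end{lemma}

\begin{proof}
$W(c)$ is a signed sum of $2^d$ dominance sums, which a range tree provides.

For the gains, build for each strip a balanced binary tree whose leaves are the points inside it, in the order of its axis $u$. Consider a node with $m$ points. On these points, the factor $\prod_{u'\ne u}\chi_{u'}(p,c)$ depends only on where the $2d-2$ cuts of the other axes fall among the $m$ points. This leaves at most $(m+1)^{2d-2}$ cases. For each case consider the sequence of terms $w(p)\prod_{u'\ne u}\chi_{u'}(p,c)$ of the node. We store its sum. We also store its largest and its smallest nonempty prefix sum among those that end at an admissible cut, together with these cuts.

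Each record is obtained from one record of each child, located by binary searches. So a strip takes time $\Ot(s^{2d-2})$, and there are $O(s)$ strips.

The points inside $Z$ are the disjoint union of $O(\log n)$ nodes. By~\eqref{eq:move}, combining their records from left to right gives the best admissible cut of $Z$ and its value relative to $W(c[v\leftarrow\min Z])$. The cut $\min Z$ itself corresponds to the empty prefix. Two evaluations of $W$ turn this into the gain.
\end{proof}

Let $1\le\Lambda\le\sqrt s$ be an integer, to be chosen in Section~\ref{sec:cost}. We distinguish three kinds of proper vectors.
\begin{itemize}[nosep]
\item A vector is \emph{narrow} if the cuts of two opposite faces lie in the same strip.
\item A vector that is not narrow is \emph{heavy} if, for two faces on different axes, more than $\Lambda$ points are inside the strips of both of their cuts.
\item Every other proper vector is \emph{light}.
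\end{itemize}
A procedure \emph{covers} a kind if it finds a proper vector whose weight is at least that of every vector of this kind. It may return nothing if the kind is empty.

\begin{lemma}[narrow vectors]\label{lem:narrow}
The narrow vectors can be covered in time $O(s^{d+1})$.
\end{lemma}

\begin{proof}
For each strip let $z$ and $z'$ be its first and last admissible cuts. The points inside $[z,z']$ are exactly the input points in some slab of $\R^d$, and there are fewer than $s$ of them. The box of a narrow vector contains only points of one such slab. Solve the problem on the points of each slab in time $O(s^d)$ by~\cite{BCNP14}, and intersect the resulting box with the slab.
\end{proof}

\subsection{Light vectors}

\begin{lemma}\label{lem:light}
The light vectors can be covered in time $\Ot\bigl((\Lambda+1)^{4d^2}s^{2d-\eps_{2d-1}}\bigr)$.
\end{lemma}

\begin{proof}
\emph{Variables.} We use $2d$ variables $i_v$, where $i_v$ is the number of a strip for the face $v$. Let $z_v$ be the first cut of that strip. For faces $v,v'$ on different axes, let $\Pi(v,v')$ be the list of the points inside both chosen strips, sorted along the axis of $v$. These lists are prepared for all pairs of strips in time $\Ot(n)$, and every point records its positions in them.

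Enumerate all ways of choosing a number $g(v,v')\in\{0,\dots,\Lambda\}$ for each ordered pair of faces on different axes. There are at most $(\Lambda+1)^{4d^2}$ ways. Fix one. Let $Z_v$ be the set of the cuts $y$ in the strip $i_v$ such that, for every $v'$ on another axis, exactly $g(v,v')$ points of $\Pi(v,v')$ have a number at most $y$ on the axis of $v$. This is an interval, possibly empty. It is found in constant time, and it does not depend on $i_{\bar v}$.

Every light vector lies in $\prod_vZ_v$ for some $g$ and some $i$ with $i_{(u,-)}<i_{(u,+)}$ for all $u$. Conversely, for such an $i$, every vector of admissible cuts in $\prod_vZ_v$ is proper.

\emph{Expansion.} For $c\in\prod_vZ_v$ we have
\[
\chi_u(p,c)=\chi_u(p,z)+\sum_{v\in\{(u,+),(u,-)\}}\sgn(v)\,[z_v<\xi_u(p)\le c_v].
\]
Multiplying out gives $W(c)=\sum_S\Delta_S$, where $S$ ranges over the sets of faces with at most one face per axis, and
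\[
\Delta_S=\sum_pw(p)\prod_{v=(u,\pm)\in S}\sgn(v)\,[z_v<\xi_u(p)\le c_v]\prod_{u\text{ without a face in }S}\chi_u(p,z).
\]
There are three types of terms.
\begin{enumerate}[label=(\roman*)]
\item $\Delta_\emptyset=W(z)$ is a signed sum of $2^d$ dominance sums. Each depends on only $d$ of the $2d$ variables.
\item $\Delta_{\{v\}}=W(z[v\leftarrow c_v])-W(z)$ depends on $c$ only through $c_v$. Its maximum over the admissible cuts of $Z_v$ is $\gain_v(Z_v,z)$. By~\eqref{eq:move}, this does not depend on $i_{\bar v}$.
\item Let $|S|\ge2$. A point contributes to $\Delta_S$ only if it is inside the strips of all the faces in $S$. For distinct $v,v'\in S$, such a point is on the lower side of $c_v$ exactly when it is among the first $g(v,v')$ points of $\Pi(v,v')$. So $\Delta_S$ is the same for all $c\in\prod_vZ_v$. It can be computed from $g$ and $i$ in time $O(\Lambda)$, and it does not depend on $i_{\bar v}$ for any $v\in S$.
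\end{enumerate}

\emph{The clique instance.} It follows that the maximum of $W$ over the admissible vectors in $\prod_vZ_v$ is
\[
\Delta_\emptyset+\sum_v\gain_v(Z_v,z)+\sum_{|S|\ge2}\Delta_S .
\]
If some $Z_v$ has no admissible cut, this expression is $-\infty$, as it should be. Add, for each axis $u$, a term that is $0$ if $i_{(u,-)}<i_{(u,+)}$ and $-\infty$ otherwise. We now have a sum of a constant number of arrays, each of which omits one of the $2d$ variables.

By Lemma~\ref{lem:oracle}, the arrays are filled in time $\Ot(\Lambda s^{2d-1})\le\Ot(s^{2d-1/2})$. Their finite entries are $s^{O(1)}$. Corollary~\ref{cor:clique}, with $k=2d-1$, maximises the sum in time $\Ot(s^{2d-\eps_{2d-1}})$, and Lemma~\ref{lem:oracle} recovers the cuts.
\end{proof}

\subsection{Heavy vectors}

When two strips share many points, the method above would have to guess too much. But these points also divide one of the two strips into many short intervals. We arrange the other faces so that they cannot distinguish neighbouring intervals, and the choice of the interval becomes the inner index of a $(\max,+)$-product.

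\begin{lemma}\label{lem:heavy}
If $\Lambda=n^{\Omega(1)}$, the heavy vectors can be covered in time $\Ot(n^d/\Lambda^{\eps_2})$.
\end{lemma}

\begin{proof}
Fix an ordered pair of faces $v_1,v_2$ on different axes; there are $O(1)$ such pairs. List the remaining faces as $v_3,\dots,v_{2d}$, ending with $v_{2d-1}=\bar v_1$ and $v_{2d}=\bar v_2$.

\emph{Groups.} Let $X$ be a strip for $v_1$. Split the strips on the axis of $v_2$ at all points inside $X$, and call the resulting intervals the \emph{gaps} of $X$. There are at most $2s$ gaps. Suppose that a strip $X'$ for $v_2$ has $a>\Lambda$ points inside both $X$ and $X'$. Then $X'$ consists of $a+1$ gaps. Divide these into at most $3a/\Lambda$ \emph{groups}, each an interval made of at most $\Lambda$ consecutive gaps. The numbers $a$ add up to at most $n$ over all pairs $(X,X')$. So there are at most $3n/\Lambda$ pairs $(X,G)$ of a strip and one of its groups.

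\emph{Cells.} Given $(X,G)$, put $Z_{v_1}=X$ and $Z_{v_2}=G$, and choose the intervals $Z_{v_3},\dots,Z_{v_{2d}}$ in order. The \emph{options} for $Z_{v_j}$ are the intervals obtained by splitting the strips on the axis of $v_j$ at all points that are inside one of the intervals chosen earlier. Each earlier interval lies in a strip, so there are $O(s)$ options. Call a complete choice a \emph{cell} if, on every axis, the interval of the lower face lies in an earlier strip than that of the upper face.

The options for each face partition its cuts. So every heavy vector lies in a cell, for a suitable pair $v_1,v_2$. Every vector of admissible cuts in a cell is proper. By construction, no point is inside two of the intervals of a cell, except for the points inside both $X$ and $G$.

\emph{The value of a cell.} Let $z_v=\min Z_v$. Let $c$ lie in the cell, and put $z'=z[v_2\leftarrow c_{v_2}]$. We claim that
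\begin{equation}\label{eq:cell}
W(c)=W(z)+\sum_{v\ne v_1}\bigl(W(z[v\leftarrow c_v])-W(z)\bigr)+\bigl(W(z'[v_1\leftarrow c_{v_1}])-W(z')\bigr).
\end{equation}
This can be checked for each point separately. A point that is not inside $X$ contributes nothing to the last bracket, and at most one of the other moves affects it. A point inside $X$ is affected only by $v_1$ and $v_2$. For such a point the right side telescopes, by moving $v_2$ first and $v_1$ second.

By~\eqref{eq:move}, the last bracket involves only points inside $X$. So it depends on $c_{v_2}$ only through the gap $\beta\subseteq G$ that contains $c_{v_2}$. Maximising~\eqref{eq:cell} over the admissible vectors of the cell with $c_{v_2}\in\beta$ therefore gives
\begin{equation}\label{eq:three}
\underbrace{W(z)+\sum_{v\ne v_1,v_2}\gain_v(Z_v,z)}_{\text{I}}
\ +\ \underbrace{\gain_{v_2}(\beta,z)}_{\text{II}}
\ +\ \underbrace{\gain_{v_1}\bigl(X,z[v_2\leftarrow\min\beta]\bigr)}_{\text{III}} .
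\end{equation}

\emph{The product.} Fix $(X,G)$ and the intervals of $v_3,\dots,v_{2d-2}$; for $d=2$ there are no such intervals. There are $O(s^{2d-4}n/\Lambda)$ ways to do so. Three choices remain: the gap $\beta\subseteq G$, an option $\alpha$ for $\bar v_1$, and an option for $\bar v_2$. The last of these lies in a single gap $\beta'$ of $X$, because its axis was split at the points inside $X$. Now consider the three parts of~\eqref{eq:three}.
\begin{itemize}[nosep]
\item Part II does not depend on the cut of $\bar v_2$. It is a function $P(\alpha,\beta)$.
\item Part III does not depend on the cut of $\bar v_1$. It involves only points inside $X$, so it depends on the cut of $\bar v_2$ only through $\beta'$. It is a function $Q(\beta,\beta')$.
\item Part I does not depend on $\beta$. Let $R(\alpha,\beta')$ be its maximum over those options for $\bar v_2$ that lie in $\beta'$ and complete $\alpha$ to a cell. Let it be $-\infty$ if there are none.
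\end{itemize}
There are $O(s)$ values of $\alpha$, and each has $O(s)$ options for $\bar v_2$. By Lemma~\ref{lem:oracle}, all three arrays are filled in time $\Ot(s^2)$. The best weight over the three remaining choices is
\[
\max_{\alpha,\beta'}\Bigl(R(\alpha,\beta')+\max_\beta\bigl(P(\alpha,\beta)+Q(\beta,\beta')\bigr)\Bigr).
\]
The inner maximum is a $(\max,+)$-product of shape $O(s)\times\Lambda\times O(s)$. Cut it into $O(s^2/\Lambda^2)$ square products of side $\Lambda$. Their finite entries are $n^{O(1)}=\Lambda^{O(1)}$. So Corollary~\ref{cor:maxplus}, with $k=2$, computes them all in time $\Ot(s^2\Lambda^{1-\eps_2})$.

The total time is $O(s^{2d-4}n/\Lambda)\cdot\Ot(s^2\Lambda^{1-\eps_2})=\Ot(n^d/\Lambda^{\eps_2})$. The maximising indices and Lemma~\ref{lem:oracle} give the cuts.
\end{proof}

\subsection{Cost}\label{sec:cost}

\begin{proof}[Proof of Theorem~C]
Put $\delta=\eps_{2d-1}/(20d^2)$ and $\Lambda=\lfloor n^\delta\rfloor$. Run the three procedures and return the best box found. Every proper vector is narrow, light or heavy, so this box is optimal.

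Lemmas~\ref{lem:oracle} and~\ref{lem:narrow} take time $\Ot(n^{d-1/2})$. Lemma~\ref{lem:light} takes time
\[
\Ot\bigl(n^{\eps_{2d-1}/5}\cdot n^{d-\eps_{2d-1}/2}\bigr)=\Ot(n^{d-0.3\,\eps_{2d-1}}).
\]
Lemma~\ref{lem:heavy} takes time $\Ot(n^{d-\delta\eps_2})$, which is the largest of the three bounds. The theorem follows for every $\eps<\eps_2\,\eps_{2d-1}/(20d^2)$.
\end{proof}

\section{Progressions and similar copies}\label{sec:ap}

This section proves Theorem~D. Let $A$ be the input set. We describe a trial that finds a copy with constant probability if there is one, and we repeat it $O(\log n)$ times.

\paragraph{One equation.} A tuple $(y_1,\dots,y_k)\in A^k$ is a copy if and only if $y_1\ne y_2$ and
\begin{equation}\label{eq:copy}
(\lambda_2-\lambda_1)(y_j-y_1)-(\lambda_j-\lambda_1)(y_2-y_1)=0\qquad(j=3,\dots,k).
\end{equation}
Use the real and imaginary parts of the left sides as the digits of one integer, in a base $n^{O(1)}$ that exceeds their absolute values. This integer is zero exactly when all its digits are. It has the form $\sum_je_j(y_j)$, for explicit functions $e_j\colon A\to\Z$ of size $n^{O(1)}$.

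\paragraph{The trial.}
\begin{enumerate}[label=\arabic*.]
\item Let $Q=n\lceil\log^2n\rceil$. Choose a random prime $p\equiv1\pmod4$ in $[Q,2Q]$ and a square root of $-1$ modulo $p$. These define a ring homomorphism $\varphi\colon\Z[i]\to\Fp$. For large $n$ the elements $\mu_j:=\varphi(\lambda_j)$ are distinct.
\item Give each element of $\Fp$ an independent uniform colour in $[k]$. If $r\in\Fp$ has colour $j$ and exactly one $y\in A$ has $\varphi(y)=r$, put $e_j'(r):=e_j(y)$. Otherwise let $e_j'(r)$ be a fixed integer of polynomial size that exceeds $k$ times the largest absolute value taken by $e_1,\dots,e_k$.
\item Let $M=\lceil p^{2/k}\rceil$. Choose independent uniform elements $a_u(m)\in\Fp$ for $u\in[k]$ and $m\in[M]$. For $x\in[M]^k$ put
\[
r_j(x):=\sum_{u=1}^k(\mu_j-\mu_u)\,a_u(x_u).
\]
This does not depend on $x_j$. Use Corollary~\ref{cor:clique} to look for an $x$ with $\sum_je_j'(r_j(x))=0$.
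\end{enumerate}
The trial takes time $\Ot(p+M^{k-\eps_{k-1}})=\Ot(n^{2-2\eps_{k-1}/k})$.

\paragraph{Correctness.} If the sum in step~3 is zero, then none of its terms has the large default value. So it selects elements $y_1,\dots,y_k$ of $A$ that satisfy~\eqref{eq:copy}. They are distinct, because their residues have distinct colours. Hence they form a copy.

Conversely, fix a copy $(y_j)$. For distinct $y,y'\in A$, the equation $\varphi(y)=\varphi(y')$ forces $p$ to divide $|y-y'|^2$. This number has only $O(1)$ prime divisors that are at least $Q$, while $p$ is drawn from $\Theta(Q/\log Q)$ primes. So with probability $1-O(1/\log n)$, no $y_j$ shares its residue with another element of $A$. Given this, with probability $k^{-k}$ each $\varphi(y_j)$ has colour $j$.

Applying $\varphi$ to~\eqref{eq:copy} shows that $\varphi(y_j)=\alpha^*+\mu_j\beta^*$ for some $\alpha^*,\beta^*\in\Fp$. We also have $r_j(x)=\alpha(x)+\mu_j\beta(x)$, where
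\[
(\alpha(x),\beta(x)):=\sum_ua_u(x_u)\cdot(-\mu_u,1).
\]
Call $x$ a \emph{hit} if this pair equals $(\alpha^*,\beta^*)$. A hit makes the sum in step~3 zero. Let $H$ be the number of hits.

Any two of the vectors $(-\mu_u,1)$ form a basis of $\Fp^2$. So $\mathbb E H=M^k/p^2\ge1$. Condition on $x$ being a hit. A tuple that differs from $x$ in exactly one coordinate is then a hit with probability $1/p$. A tuple that differs from $x$ in at least two coordinates is a hit with probability $1/p^2$. Since $M\le p$, this gives $\mathbb E H^2\le\mathbb E H\,(1+k+\mathbb E H)$, and hence
\[
\Pr[H>0]\ge\frac{(\mathbb E H)^2}{\mathbb E H^2}\ge\frac1{k+2}.
\]
So a trial succeeds with constant probability, which proves Theorem~D.\qed

\section{What is known and what is new}\label{sec:novelty}

\paragraph{Thin products (Part~I).} \emph{Known.} The base case is the data structure of Alman and Vassilevska Williams~\cite{AV26}, in the form given by Majdoddin~\cite{Maj26}. The principle of cutting an expansion at a low order, so that each query meets few terms, also comes from these papers.

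The identity~\eqref{eq:exchange} is a variant of the swap identity of~\cite{ALP26,Fis26}. They antisymmetrise, whereas we symmetrise and add a control bit so that the exchange has no fixed point. Three further ingredients are theirs: the alternative between many exchanges and many corrections, the use of fast matrix multiplication on the corrections, and the induction on the order.

\emph{New, to our knowledge.} Theorem~A is new for $k\ge3$. Its proof rests on two steps that are not in those algorithms. One is the unbalanced stopping rule, which leaves only $D^{q/2}$ terms. The other is the transfer of the corrections of an exchange leaf into the inner dimension of a data structure of lower order.

\paragraph{The reductions (Part~II).} \emph{Known.} Choosing a modulus prime by prime from counts supplied by the called algorithm is the method of~\cite[Part~II]{Maj26}. It has precedents in~\cite{CL15,CH20,FKP24} and in a footnote of~\cite{AV26}. We need only one modulus per piece, because Theorem~A pays for a large one. The scaling in Corollary~\ref{cor:maxplus} is standard; see~\cite{VW13}. The elimination in Corollary~\ref{cor:tw} is the usual one~\cite{Dec99}; its connection to hypercliques was studied by Bringmann and Slusallek~\cite{BS21}.

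In Section~\ref{sec:box}, the trees of prefix sums follow~\cite{DGM96,CDP09}. The successive splitting in Lemma~\ref{lem:heavy} follows the partition of Overmars and Yap~\cite{OY91}. In Section~\ref{sec:ap}, hashing to a convolution problem follows P\u atra\c scu~\cite{Pat10}. The linear forms $r_j$ are the classical encoding of progressions by hypercliques, which Dudek et al.~\cite{DFG26} use for dense sets.

\emph{New, to our knowledge.} Theorem~\ref{thm:exact} is new for $k\ge3$, and Theorem~B is new for $3\le h<k\le2h$. So is the reduction from boxes to weighted cliques in Lemmas~\ref{lem:light} and~\ref{lem:heavy}, and with it Theorem~C. Theorem~D is new for $k\ge4$.

\paragraph{What remains open.} Section~\ref{sec:exact} hashes the weights, so it does not apply to real numbers. Section~\ref{sec:box} relies on every face being independent of the opposite one. Klee's measure problem and weighted depth have no such pairs of variables, and our reduction does not extend to them.

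\begin{problem}
Can Maximum-Weight Box with real weights be solved in time $O(n^{d-\eps})$? Can Klee's measure problem in three dimensions be solved in time $O(n^{3/2-\eps})$?
\end{problem}

\end{document}
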